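# Savin's theorem and Brakke regularity for the abelian Higgs flow, and the Gibbons problem in every multiplicity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the gradient flow of the self-dual abelian Higgs energy on $\mathbb R^n$, $n\ge3$. We prove that nontrivial ancient solutions of almost unit density are static straight vortices. We deduce a Brakke regularity theorem, with $C^{2,\alpha}$ estimates for the zero set that are uniform in the singular limit. We also prove that a static or ancient solution whose vortex set lies in a tube is two-dimensional, whatever its multiplicity. This answers a question of De Philippis, Halavati and Pigati. Following Savin, we treat the vortex set as if it solved an equation by itself.

## 1. Introduction

Let $n=m+2\ge3$ and write $x=(y,z)\in\mathbb R^2\times\mathbb R^m$. For a complex function $u$ and a real one-form $A$, put
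$$D=d-iA,\qquad F=dA,\qquad w=\tfrac12(1-|u|^2),\qquad e_\varepsilon=|Du|^2+\varepsilon^2|F|^2+\varepsilon^{-2}w^2 .$$
Here $|F|^2=\sum_{j<k}F_{jk}^2$. With $\langle a,b\rangle=\operatorname{Re}(a\bar b)$, the gradient flow of $\int e_\varepsilon$ is
$$\partial_tu=D_jD_ju+\varepsilon^{-2}wu,\qquad \partial_tA_k=\partial_jF_{jk}+\varepsilon^{-2}\langle D_ku,iu\rangle. \tag{1.1}$$
All solutions are smooth. Except in Theorem 2, we take $\varepsilon=1$ and write $e=e_1$. A solution on $\mathbb R^n\times(-\infty,0]$ is *ancient*. Entire critical points are the static ancient solutions.

The *vortex set* is the subset of space-time
$$Z=\{|u|^2\le 6/7\}=\{w\ge1/14\}.$$
For $X=(x,t)$ let $\|X\|=(|x|^2+|t|)^{1/2}$. Set $P_R(X_0)=\{t\le t_0,\ \|X-X_0\|\le R\}$ and $P_R=P_R(0)$. With $s=t_0-t>0$, define
$$\rho_{X_0}(x,t)=(4\pi s)^{-m/2}\exp\Big(-\frac{|x-x_0|^2}{4s}\Big),\qquad \Theta(X_0,s)=\int (e_\varepsilon\rho_{X_0})(x,t_0-s)\,dx .$$

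We use Taubes' classification [T, JT] of the finite-energy solutions of
$$D_1u+iD_2u=0,\qquad F_{12}=w\qquad\text{on }\mathbb R^2. \tag{1.2}$$
Up to gauge they correspond bijectively, through their zeros, to unordered $N$-tuples of points, $N\ge0$, and their energy is $2\pi N$. A *straight $N$-vortex* is the static pullback of such a solution to $\mathbb R^n$, up to gauge and Euclidean isometries. The case $N=0$ is the vacuum.

### Previous results

As $\varepsilon\to0$, critical points concentrate on stationary varifolds of codimension two (Pigati–Stern [PS]). Solutions of (1.1) concentrate on Brakke flows (Parise–Pigati–Stern [PPS]).

De Philippis, Halavati and Pigati [DHP] proved that entire critical points with density at infinity close to $2\pi$ are straight vortices if $n\le4$, or if they are minimizers. Nguyen and Wang [NW2] removed both restrictions and proved uniform $C^{2,\alpha}$ estimates for critical points. These results concern static solutions of multiplicity one. Badran [B] classified the stable critical points with natural energy growth for $n\le4$.

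To our knowledge, two problems remained open.

* **The flow.** Do rigidity and uniform regularity at almost unit density hold for (1.1)? The corresponding question for the Allen–Cahn flow goes back to Ilmanen [I] and was answered in [NW1].
* **Higher multiplicity.** Is a critical point two-dimensional if $|u|\to1$ as $|y|\to\infty$, uniformly in $z$? This is raised in [DHP], after the statement of their Gibbons conjecture. They note that it fails for the Ginzburg–Landau equation without magnetic field (see [DPMR]) and write: "It is not clear if such rigidity with higher multiplicity should be expected for the energy considered in the present work."

### New results

The natural energy growth of an ancient solution is
$$\iint_{P_R}e\,dx\,dt=O(R^n)\qquad(R\to\infty). \tag{1.3}$$
For a static solution this means $\int_{B_R}e=O(R^{n-2})$. Under (1.3), the limit $\Theta_\infty=\lim_{s\to\infty}\Theta(X_0,s)$ exists and does not depend on $X_0$ (Section 2).

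**Theorem 1 (rigidity).** There is $\tau(n)>0$ such that every ancient solution satisfying (1.3) and $\Theta_\infty\le2\pi+\tau$ is the vacuum or a straight $1$-vortex.

**Theorem 2 (Brakke regularity).** Given $n$, $\Lambda$ and $\alpha\in(0,1)$, there is $\delta>0$ with the following property. Let $0<\varepsilon\le\delta$, and let $(u,A)$ solve (1.1) on $\mathbb R^n\times[-2/\delta,0]$ with
$$\varepsilon^2|F|\le w,\qquad \varepsilon|Du|\le2w, \tag{1.4}$$
$$\int_{B_r(x)}e_\varepsilon(\cdot,t)\le\Lambda r^m\quad\text{for all }x,r,t. \tag{1.5}$$
Suppose that $0\in Z$ and $\Theta(0,1/\delta)\le2\pi+\delta$. Then, after a rotation, the zero set of $u$ in $\{|y|<1,\ |z|<1,\ -1<t\le0\}$ is a graph $y=\zeta(z,t)$ with
$$\|\zeta\|_{C^{2+\alpha,1+\alpha/2}}\le1 .$$
Its normal velocity $\mathbf v$ and mean curvature $\mathbf H$ satisfy $|\mathbf v-\mathbf H|\le\varepsilon^\alpha$.

The bounds (1.4) are the ones assumed in the excess decay theorem of [DHP]. They are automatic for ancient solutions satisfying (1.3). The proof of Lemma 2.1 also shows that they propagate from the initial data along bounded solutions.

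**Theorem 3 (Gibbons property in every multiplicity).** Let $(u,A)$ be an ancient solution, for example an entire critical point. Assume that (1.3) holds or that $F$ is bounded. If $Z\subset\{|y|\le K\}$ for some $K$, then $(u,A)$ is a straight $N$-vortex for some $N\ge0$. In particular this holds if $|u|\to1$ uniformly as $|y|\to\infty$.

Theorem 3 assumes neither stability nor any restriction on the degree or the value of the density. Rigidity fails if the zero set may widen like a small power of $|z|$. Indeed, by [B, Theorem 2], each curve $\{y^N=z\}\subset\mathbb C^2$ is the zero set of a critical point satisfying (1.3).

### Method and credit

The idea we take from Savin [S2] is to work directly with the level set as if it solved an equation. This is valid above a threshold height. It gives an improvement of flatness in $L^\infty$, which is iterated from infinity as in [S1].

Savin obtains the equation from barriers, which are not available for a gauge system. We show instead that the coordinate functions have an approximate mean value property at every point of $Z$, namely (3.3) below. It comes from a weighted form of Huisken's formula [H]; the unweighted form for (1.1) is used in [PPS]. For varifolds and Brakke flows, weighted monotonicity was combined with Savin's method by De Philippis, Gasparetto and Schulze [DGS].

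For static solutions, the inequality (2.5) and the resulting monotonicity of the cylindrical excess are due to Nguyen and Wang [NW2]. They combine these with the multiplicity-one excess decay of [DHP]. We replace that decay by a second-moment identity valid in every multiplicity. Li and Orriols [LO, Lemma 2.8] prove a related convexity on the vortex moduli space.

Section 5 uses White's point selection [W] and a projection onto the translation modes, as in [WW, NW1, NW2].

Apart from standard parabolic theory, we quote only Taubes' classification and the nondegeneracy of the planar $1$-vortex, stated in Section 5.

## 2. Basic estimates

Indices $j,k$ run over $1,\dots,n$, and indices $p,q$ over $3,\dots,n$. Define vectors in $\mathbb C\times\mathbb R^n$ by
$$U_j=(D_ju,(F_{jk})_k),\qquad U_0=(\partial_tu,\partial_tA),\qquad U_v=v_jU_j\quad(v\in\mathbb R^n).$$
Let $\nabla_j(\phi,\beta)=(D_j\phi,\partial_j\beta)$, and put
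$$\mathcal S_{jk}=e\,\delta_{jk}-2U_j\cdot U_k,\qquad \xi=w^2-|F|^2=e-\sum_j|U_j|^2,\qquad \kappa=\sum_p|U_p|^2 .$$
Finally, let $F^z=(F_{pq})$, $\psi_{jk}=2\langle iD_ju,D_ku\rangle$ and $\mathcal L=\partial_t-\Delta+|u|^2$.

From (1.1), $[D_j,D_k]=-iF_{jk}$ and $dF=0$ one computes
$$\partial_te=2\partial_j(U_0\cdot U_j)-2|U_0|^2,\qquad \partial_k\mathcal S_{jk}=-2U_0\cdot U_j, \tag{2.1}$$
$$\mathcal Lw=|Du|^2,\qquad \mathcal LF=\psi,\qquad \mathcal L(w\mp F_{12})=|D_1u\pm iD_2u|^2+|D_zu|^2. \tag{2.2}$$
Differentiating (1.1) shows that each of $U_0,\dots,U_n$ solves the linear system
$$\partial_tW=\nabla_j\nabla_jW-\mathcal VW, \tag{2.3}$$
where $\mathcal V$ is symmetric and, for $W=(\phi,\beta)$,
$$\mathcal VW\cdot W=(|u|^2-w)|\phi|^2+|u|^2|\beta|^2+4\langle i\beta_kD_ku,\phi\rangle .$$
The Bogomolny identity reads
$$\begin{aligned}e={}&|D_1u\pm iD_2u|^2+(w\mp F_{12})^2+\kappa-|F^z|^2\\&\pm\big(F_{12}+\partial_1\langle D_2u,iu\rangle-\partial_2\langle D_1u,iu\rangle\big).\end{aligned} \tag{2.4}$$

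Let $T\in(0,\infty]$. We call a solution *admissible* on $-T\le t\le0$ if it is defined for $-T-1\le t\le0$ and satisfies $|F|\le w$ and $|Du|\le2w$ there. In that case
$$\xi\ge0,\qquad \kappa\le e\le6w^2,\qquad |\nabla w|\le2w .$$

**Lemma 2.1.** An ancient solution satisfying (1.3), or the hypotheses of Theorem 3, is admissible. In any orthonormal coordinates it satisfies
$$|F_{12}|+|F^z|\le w. \tag{2.5}$$

*Proof.* If a function $g$ on $\mathbb R^n\times(-\infty,0]$ satisfies $(\partial_t-\Delta)g\le-g^2$ on $\{g>0\}$, then $g\le0$. To see this, compare $g$ on $B_R\times(-R^2,0]$ with
$$(t+R^2)^{-1}+(4n+24)R^2(R^2-|x|^2)^{-2}$$
and let $R\to\infty$. By (2.2) this applies to $g=-w$, so $w\ge0$.

Let $\Omega$ be a constant two-form with $|\Omega(v,v')|\le|v||v'|$. Writing $Du=v+iv'$ with $v,v'$ real, we have $\Omega\cdot\psi=2\Omega(v,v')\le|Du|^2$. Hence $g=(\Omega\cdot F-w)_+$ satisfies $\mathcal Lg\le0$ weakly. In particular $g$ and $g^2$ are subcaloric.

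Under (1.3), the bound $g^2\le Ce$ and the mean value inequality give
$$g(X)^2\le CR^{-n-2}\iint_{P_R(X)}e\longrightarrow0 .$$
If instead $F$ is bounded, testing with a cutoff gives $\iint_{P_R}|u|^2g\le CR^n$. When $Z$ lies in a tube we also have $|Z\cap P_R|\le CR^n$. Thus $\iint_{P_R}g\le CR^n$, and again $g=0$.

Taking all $\Omega$ of norm one gives $|F|\le w$. Taking $\Omega=\pm dy_1\wedge dy_2+\Omega'$, with $\Omega'$ a form in $z$ of norm at most one, gives (2.5).

Finally, (2.3) and Kato's inequality give $\mathcal L|Du|\le(w+2|F|)|Du|\le3w|Du|$. Where $g=|Du|-2w$ is positive, we obtain $\mathcal Lg\le|Du|(3w-2|Du|)\le-2g^2$. Hence $g\le0$. ∎

We shall use the following comparison principle. Let $\gamma>0$ and $b,M\ge0$. Suppose that $g\le M$ on $\bar B_r\times[-r,0]$, and that $(\partial_t-\Delta+\gamma)g\le0$ wherever $g>b$. Then
$$g(0,0)\le b+CM\exp(-cr), \tag{2.6}$$
where $C,c>0$ depend only on $n$ and $\gamma$. A suitable barrier is
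$$b+M\exp(-\gamma(t+r))+2M\exp(-\sqrt{\gamma/n}\,r)\sum_j\cosh(\sqrt\gamma\,x_j).$$

Define the backward distance to the vortex set by
$$d(X)=\min\Big\{t+T,\ \inf\{|x-x'|+t-t':X'\in Z,\ t'\le t\}\Big\}.$$

**Lemma 2.2.** For admissible solutions the following hold, with constants depending only on $n$ and the order of differentiation.

(a) All covariant space-time derivatives of $U_0,\dots,U_n$ are bounded.

(b) Any sequence with $T\to\infty$ subconverges smoothly on compact sets, after time-independent gauge changes, to an admissible ancient solution.

(c) Outside $Z$, solutions of (2.3) satisfy $(\partial_t-\Delta+1)|W|^2\le0$. Moreover,
$$w+e+|U_0|^2\le C\exp(-c\,d). \tag{2.7}$$

*Proof.* (a) The field $U=(U_1,\dots,U_n)$ is bounded. By (1.1),
$$[\partial_t-D_kD_k,D_j]\phi=-2iF_{jk}D_k\phi-i\langle D_ju,iu\rangle\phi .$$
If the derivatives of $U$ of order less than $l$ are bounded, differentiating (2.3) therefore gives
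$$(\partial_t-\Delta)|\nabla^lU|^2\le-2|\nabla^{l+1}U|^2+C(1+|\nabla^lU|^2).$$
The interior Bernstein argument bounds $\nabla^lU$ by induction. The equations then bound $U_0$ and the time derivatives.

(b) Choose the gauge with $x_jA_j(x,0)=0$, so that $A_k(x,0)=\int_0^1 r\,x_jF_{jk}(rx,0)\,dr$. By (a), $A$ and then $u$ are locally bounded with all their derivatives.

(c) Outside $Z$ we have $\mathcal V\ge1-7w\ge\frac12$ and $(\partial_t-\Delta)w\le-(1-6w)w\le-w/2$. Apply (2.6) with $b=0$ and $r<d/2$. ∎

In particular, an admissible ancient solution with $Z=\emptyset$ is the vacuum.

Fix $X_0$, write $\rho=\rho_{X_0}$ and $s=t_0-t$, and set
$$G=G_{X_0}=(4\pi s)^{-m/2}\exp\Big(-\frac{|z-z_0|^2}{4s}\Big),$$
$$\mathcal D_{X_0}=\Big(2\Big|U_0-\frac{U_{x-x_0}}{2s}\Big|^2+\frac\xi s\Big)\rho\ \ge0,\qquad Q=\Big|U_0-\frac{U_{(0,z-z_0)}}{2s}\Big|^2 .$$

**Lemma 2.3.** Let the solution be admissible and let $f(x)$ be a polynomial. With integrals taken over $\mathbb R^n$ at time $t_0-s$,
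$$\frac d{ds}\int fe\rho=\int f\,\mathcal D_{X_0}+\int\rho\,\mathcal S:\nabla^2f. \tag{2.8}$$
If all $y$-moments of $e+|U_0|^2$ grow at most polynomially in $(z,t)$, then also
$$\frac d{ds}\int feG=\int f\Big(2Q-\frac\kappa s\Big)G+\int G\,\mathcal S:\nabla^2f. \tag{2.9}$$

*Proof.* Let $\Psi$ be $\rho$ or $G$. Test the first identity in (2.1) with $f\Psi$ and the second with $f\nabla\Psi-\Psi\nabla f$. The terms containing $\nabla f$ cancel in the sum, leaving
$$\frac d{dt}\int fe\Psi=\int f\big(e\,\partial_t\Psi-2\Psi|U_0|^2-4U_0\cdot U_{\nabla\Psi}+\mathcal S:\nabla^2\Psi\big)-\int\Psi\,\mathcal S:\nabla^2f .$$
The expression in parentheses equals
$$e(\partial_t+\Delta)\Psi-2\Psi|U_0+U_{\nabla\log\Psi}|^2-2\Psi\,U_j\cdot U_k\,\partial_{jk}\log\Psi .$$
Now use $(\partial_t+\Delta)\rho=-\rho/s$ and $(\partial_t+\Delta)G=0$. ∎

Consider an admissible ancient solution. By (2.8), $\int e\rho_{X_0}\,dx$ increases to a limit $\Theta_\infty\in[0,\infty]$ as $t\to-\infty$.

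This limit is the same for all centres, including those with $t_0>0$. Indeed, the ratio of two kernels tends to $1$ uniformly on $|x|\le|t|^{2/3}$, and the complement contributes $o(1)$ because $e$ is bounded. Using the centre $(x,t+r^2)$, we obtain (1.5) with $\Lambda=C(n)\Theta_\infty$.

Define
$$\Theta_*=\inf\{\Theta_\infty:\ \text{admissible ancient solutions with }Z\ne\emptyset\}.$$
Since $|\nabla w|\le2w$, a unit ball centred at a point of $Z$ carries a definite amount of energy. So $\Theta_*>0$. The straight $1$-vortex shows that $\Theta_*\le2\pi$. Equality is proved in Section 4.

## 3. Improvement of flatness for the vortex set

**Lemma 3.1.** For each $\omega>0$ there is $s_\omega\ge1$ such that $\Theta(X,s_\omega)\ge\Theta_*-\omega$ for every admissible solution and every $X\in Z$ with $t-s_\omega\ge-T$.

*Proof.* Otherwise there are solutions and points $X_\nu\in Z$ with $\Theta(X_\nu,\nu)<\Theta_*-\omega$. Translate $X_\nu$ to the origin and apply Lemma 2.2(b). The limit has $0\in Z$, and by monotonicity it has $\Theta_\infty\le\Theta_*-\omega$. This is impossible. ∎

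In this section solutions are admissible and satisfy (1.5). Constants depend on $n$ and $\Lambda$.

A solution is *$\delta$-pinched at $(X_0,R)$* if $X_0\in Z$, $R\ge1/\delta$, $t_0-3(R/\delta)^2\ge-T$, and
$$\Theta(X,s)\le\Theta_*+\delta\qquad\text{for }X\in P_{R/\delta}(X_0),\quad 0<s\le(R/\delta)^2 .$$
An affine map $f:\mathbb R^n\to\mathbb R^2$ is *$\theta$-flat at $(X_0,R)$* if
$$|f(x)|\le\theta\Big(1+\frac{\|X-X_0\|^2}{R^2}\Big)\qquad\text{for all }X\in Z\text{ with }t\le t_0 .$$
We write $|\nabla f|$ for the operator norm.

**Lemma 3.2 (initial flatness).** For each $\eta>0$ there is $\delta>0$ with the following property. If a solution is $\delta$-pinched at $(X_0,R)$, then some affine map whose gradient has orthonormal rows is $\eta R$-flat at $(X_0,R)$.

*Proof.* Take counterexamples with $X_0=0$ and $\delta_\nu\to0$. Rescale space by $R_\nu^{-1}$ and time by $R_\nu^{-2}$, and multiply $e,U_j,U_0$ by $R_\nu^2,R_\nu,R_\nu^2$ respectively. This preserves (1.5), (2.1) and (2.8).

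Fix $t_1=-2\eta^{-2}$ and $J=(t_1-2,t_1-1)$. After passing to a subsequence:

* the rescaled vortex sets converge locally in the Hausdorff sense to a set $Z_\infty\ni0$;
* $e_\nu(\cdot,t_1)\,dx\rightharpoonup\mu$;
* $e_\nu\,dx\,dt\rightharpoonup\bar\mu$ on $\mathbb R^n\times J$.

By (2.7), $\mu$ is supported in $\Sigma=\{x:(x,t_1)\in Z_\infty\}$.

Let $(x,t)\in Z_\infty$ with $t>t_1$. The function $x'\mapsto\int\rho_{(x',t)}\,d\mu$ is at most $\Theta_*$, and by Lemma 3.1 it equals $\Theta_*$ at $x$. Its gradient vanishes there, so $x$ is the barycentre of the nonzero measure $\rho_{(x,t)}\mu$. Hence $x$ lies in the affine hull $\Pi$ of $\Sigma$. In particular $0\in\Pi$.

We claim that $\dim\Pi\le m$. Let $x'\in\Sigma$, and choose points $X_\nu\to(x',t_1)$ in the rescaled vortex sets. By pinching, Lemma 3.1 and (2.8), the integral of $\mathcal D_{X_\nu}$ over $\mathbb R^n\times J$ tends to zero. The fields $U_j$ are bounded in $L^2_{\rm loc}$. It follows that $U_0$ is bounded in $L^2_{\rm loc}(\mathbb R^n\times J)$, and that
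$$U_0-\frac{U_{x-x'}}{2(t_1-t)}\to0\quad\text{in }L^2_{\rm loc}(\mathbb R^n\times J).$$
Subtracting these relations for different $x'\in\Sigma$ gives $U_v\to0$ for every $v\in\Pi$. By (2.1),
$$\partial_ve_\nu=2\partial_k(U_k\cdot U_v)-2U_0\cdot U_v\to0$$
in distributions. So $\bar\mu$ is invariant under translations in $\Pi$. It is nonzero by Lemma 3.1, and $\bar\mu(B_r\times J)\le\Lambda r^m$ for all $r$. The claim follows.

Choose a linear map $f$ with orthonormal rows that vanishes on $\Pi$. For large $\nu$, we have $|f|\le\eta$ on the part of the rescaled vortex set in $P_{1/\eta}$. Outside $P_{1/\eta}$ we have $|f|\le\|X\|\le\eta\|X\|^2$. This contradicts the choice of the sequence. ∎

**Proposition 3.3 (improvement of flatness).** There are $\sigma\in(0,\frac12)$, $\delta_1>0$ and $C_0$ with the following property. Suppose that the solution is $\delta_1$-pinched at $(X_0,R)$ and that $f$ is $\theta$-flat at $(X_0,R)$, where
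$$|\nabla f|\le2,\qquad R^{1/4}\le\theta\le R .$$
Then some affine map $\tilde f$ with $|\nabla\tilde f-\nabla f|\le C_0\theta/R$ is $\sigma^{3/2}\theta$-flat at $(X_0,\sigma R)$.

*Proof.* Let $X_0=0$ and $\mathcal N(X)=1+\|X\|^2/R^2$. We will choose $\omega\in(0,1)$, and then $\delta_1\le\omega$ small in terms of $\omega$. The constants $C$ do not depend on $\omega$.

For $-2R^2\le t\le0$, flatness and (2.7) give
$$\begin{cases}|f|\le C\theta\mathcal N&\text{where }d\le R^{1/4},\\ |f|\le CR\,\mathcal N\ \text{ and }\ e+|U_0|^2\le C\exp(-cR^{1/4})&\text{where }d>R^{1/4}.\end{cases} \tag{3.1}$$
Define on $P_R$
$$h(X)=\Theta_*^{-1}\int (fe\rho_X)(x',-2R^2)\,dx' .$$
Differentiating the kernel and using (3.1) and (1.5), we get
$$|h|+R|\nabla h|+R^2|\nabla^2h|+R^2|\partial_th|\le C\theta\quad\text{on }P_R. \tag{3.2}$$

The mean value property on the vortex set is
$$|f(x)-h(X)|\le C\sqrt\omega\,\theta\qquad\text{for every }X\in Z\cap P_R. \tag{3.3}$$
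To prove it, fix such an $X$. Let $\iint$ denote integration over $x'\in\mathbb R^n$ and $-2R^2\le t'\le t-s_\omega$. Pinching, Lemma 3.1 and (2.8) with weight $1$ give
$$\iint\mathcal D_X\le2\omega .$$
Next apply (2.8) with weight $|x'-x|^4$. We have $|\mathcal S|\le Ce$, and (1.5) gives $\int|x'-x|^l e\rho_X\le C_ls^{l/2}$. Therefore
$$\iint|x'-x|^4\,\mathcal D_X\le CR^4 .$$
By Cauchy–Schwarz, $\iint\mathcal N\mathcal D_X\le C\sqrt\omega$.

For $s\ge1$ we also have $\mathcal D_X\le C(e+|U_0|^2)(1+|x'-x|^2/s)\rho_X$. So (3.1) gives
$$\iint|f|\,\mathcal D_X\le C\sqrt\omega\,\theta+CR^5\exp(-cR^{1/4})\le C\sqrt\omega\,\theta+C .$$
At time $t-s_\omega$, we use $|\Theta(X,s_\omega)-\Theta_*|\le\omega$ and $|f(x)|\le2\theta$ to get
$$\Big|\int fe\rho_X-\Theta_*f(x)\Big|\le2\omega\theta+C\sqrt{s_\omega}.$$
Since $\nabla^2f=0$, integrating (2.8) yields $|f(x)-h(X)|\le C\sqrt\omega\,\theta+C\sqrt{s_\omega}$. As $\theta\ge\delta_1^{-1/4}$, this proves (3.3) when $\delta_1$ is small.

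Set $\tilde f(x)=f(x)-h(0)-\nabla h(0)x$. On $Z\cap P_R$, (3.2) and (3.3) give
$$|\tilde f(x)|\le C\theta\big(\sqrt\omega+\|X\|^2/R^2\big).$$
On $Z\setminus P_R$ the same bound follows from the flatness of $f$ and (3.2). Choose $\sigma$ with $C\sigma^{1/2}\le1$, and take $\omega=\sigma^4$. ∎

**Corollary 3.4.** For each sufficiently small $\eta>0$ there is $\delta\in(0,\eta^{4/3}]$ with the following property. Suppose that the solution is $\delta$-pinched at $(X_0,R)$. Then there is an affine map $f_R$, whose gradient has orthonormal rows, that is $\eta R$-flat at $(X_0,R)$.

Given any such $f_R$, there are affine maps $f_r$, for all $r=\sigma^lR\ge1/\delta$ with $l\in\mathbb N$, such that $f_r$ is $\theta_r$-flat at $(X_0,r)$ and
$$\theta_r=\eta r(r/R)^{1/2}+r^{1/4},\qquad |\nabla f_{\sigma r}-\nabla f_r|\le C_0\frac{\theta_r}r,\qquad|\nabla f_r-\nabla f_R|\le C\eta\le\tfrac12 .$$

*Proof.* Apply Lemma 3.2 and iterate Proposition 3.3. Its hypotheses persist because $\sigma^{3/2}\theta_r\le\theta_{\sigma r}$ and $\sum_r\theta_r/r\le C(\eta+\delta^{3/4})\le C\eta$. ∎

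Put $r(X,X')=1+|z-z'|+|t-t'|^{1/2}$.

**Proposition 3.5.** There is $\tau(n)\in(0,1)$ with the following property. If an admissible ancient solution has $Z\neq\emptyset$ and $\Theta_\infty\le\Theta_*+\tau$, then after a rotation there is $K$ such that
$$|y-y'|\le K\,r(X,X')^{1/4}\qquad\text{for all }X,X'\in Z. \tag{3.4}$$

*Proof.* Here (1.5) holds with $\Lambda=C(n)$. Fix $\eta$ and $\delta$ as in Corollary 3.4, and take $\tau=\delta$. The solution is $\delta$-pinched at $(X_0,R)$ for every $X_0\in Z$ and every $R\ge1/\delta$.

Fix $X_0\in Z$ and let $r_l=\sigma^{-l}/\delta$. Apply Corollary 3.4 with $R=r_\nu$, and let $\nu\to\infty$ along a diagonal subsequence. We obtain maps $f_l$ that are $r_l^{1/4}$-flat at $(X_0,r_l)$. Their gradients have singular values in $[\frac12,\frac32]$ and converge to a linear map $\mathsf L$, with $|\nabla f_l-\mathsf L|\le Cr_l^{-3/4}$.

Hence $|\mathsf L(x-x_0)|\le Cr_l^{1/4}$ on $Z\cap P_{r_l}(X_0)$. For the $m$-plane $\Pi(X_0)=\ker\mathsf L$, this gives
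$$\operatorname{dist}(x-x_0,\Pi(X_0))\le C(1+\|X-X_0\|)^{1/4}\qquad(X\in Z,\ t\le t_0). \tag{3.5}$$

The plane does not depend on $X_0$. Indeed, let $\mu$ be a subsequential limit of $R^2e(Rx,-R^2)\,dx$ as $R\to\infty$. It is nonzero because $\Theta_\infty>0$. It satisfies $\mu(B_r(x))\le\Lambda r^m$ for all $x$ and $r$, so it gives no mass to subspaces of dimension less than $m$. By (3.5) and (2.7), it is supported in every $\Pi(X_0)$. These planes therefore coincide.

Rotate the common plane to $\{y=0\}$. Absorbing $|y-y_0|$ from the right side of (3.5) gives (3.4). ∎

## 4. Rigidity in every multiplicity

**Proposition 4.1.** An admissible ancient solution satisfying (2.5) and (3.4) is a straight $N$-vortex.

*Proof.* We may assume $Z\ne\emptyset$. Then $\Theta_\infty>0$, so by (2.7) the set $Z$ contains points with arbitrarily negative times. Thus $d$ is finite.

Fix any $X_0$ with $t_0\le0$. Constants may depend on $n$, on $K$ and on an upper bound for $d(X_0)$. In particular they are uniform over $X_0\in Z$.

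**Step 1: slices.** Applying (3.4) to nearest points of $Z$ gives, for arbitrary $X$ and $X'$,
$$|y-y'|\le C\big(r(X,X')^{1/4}+d(X)+d(X')\big).$$
Choose $\bar y(z,t)$ minimizing $d(\cdot,z,t)$ up to an error $1$. Then $|y-\bar y|\le C(1+d)$ and $|y-y_0|\le C(r(X,X_0)^{1/4}+d)$. By (2.7),
$$w+|U_0|^2\le C\exp(-c|y-\bar y|),\qquad \int|y-y_0|^l(e+|U_0|^2)\,dy\le C_l\,r(X,X_0)^{l/4}. \tag{4.1}$$
The fields also decay exponentially in $|y|$, locally uniformly in $(z,t)$. In particular (2.9) applies.

The flux $\Phi=\int F_{12}\,dy$ is constant, because $\partial_pF_{12}$ and $\partial_tF_{12}$ are divergences in $y$ of decaying fields. After a reflection, $\Phi\ge0$. By (2.4) and (2.5), the bounded function
$$\mathcal E(z,t)=\int e\,dy-\Phi$$
satisfies $\mathcal E\ge\int\kappa\,dy$. At time $t_0-s$ define
$$a=\int eG-\Phi=\int\mathcal EG\,dz,\qquad b=\int\kappa G,\qquad\bar b=\int(\kappa+\xi)G,$$
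$$q=\int QG,\qquad I=\int|y-y_0|^2eG .$$
Then $0\le b\le\min(a,\bar b)$. Since $\mathcal S_{11}+\mathcal S_{22}=2(\kappa+\xi)$, formula (2.9) gives
$$a'=2q-b/s, \tag{4.2}$$
$$I'=4\bar b+2\int|y-y_0|^2QG-\frac1s\int|y-y_0|^2\kappa G. \tag{4.3}$$
By (4.1), $\int|y-y_0|^2\kappa G\le I\le Cs^{1/4}$ for $s\ge1$. Integrating (4.3), we find
$$\int_1^S\Big(\bar b+\int|y-y_0|^2\Big(Q+\frac\kappa s\Big)G\Big)ds\le CS^{1/4}. \tag{4.4}$$

**Step 2: the excess vanishes at infinity.** We claim that for each $\eta>0$ there is $L$ such that, for all $(z,t)$,
$$\mathcal E(z,t)\le\eta+L\int_{t-L}^t\int_{|z'-z|<L}(\kappa+\xi)\,dx'\,dt'. \tag{4.5}$$
If not, take violations at points $(z_\nu,t_\nu)$ with $L=\nu$. Translate $(\bar y(z_\nu,t_\nu),z_\nu,t_\nu)$ to the origin and pass to a limit. Since $\mathcal E$ is bounded, the limit has $\kappa=\xi=0$, and hence $|F_{12}|=w$. By (4.1), its slice $\{z=0,t=0\}$ has flux $\Phi$ and energy at least $\Phi+\eta$.

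In particular $w(\cdot,t)\not\equiv0$ for $t$ near $0$. Since $|\nabla w|\le2w$, we have $w>0$ everywhere at these times. So $F_{12}=\pm w$ there, with a fixed sign, and (2.2) gives $D_1u\pm iD_2u=0$. By (2.4) the energy of the slice is $\pm\Phi\le\Phi$. This contradiction proves (4.5).

Multiply (4.5) by $G$ and integrate over $z\in\mathbb R^m$ and $S\le s\le2S$. The region $|z-z_0|>S^{2/3}$ is negligible as $S\to\infty$. In the remaining region, $G(z,t)\le2G(z',t')$ for the points $(z',t')$ occurring in (4.5), once $S$ is large. Hence, by (4.4),
$$\frac1S\int_S^{2S}a\le\eta+o(1)+\frac{C_L}S\int_S^{3S}\bar b=\eta+o(1).$$
Thus $\liminf_{s\to\infty}a=0$. Integrating (4.2) and using (4.4) on dyadic intervals gives
$$a(S)+2\int_S^\infty q\,ds=\int_S^\infty\frac bs\,ds\le CS^{-3/4}\qquad(S\ge1). \tag{4.6}$$

**Step 3: $Z$ lies in a tube.** Since $G\ge\rho$, we have $\Phi=\lim\int eG\ge\Theta_\infty>0$. Let $Y(s)=\int(y-y_0)eG$. By (2.9), Cauchy–Schwarz, (4.4) and (4.6),
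$$\int_S^{2S}|Y'|\le\int_S^{2S}\!\!\int|y-y_0|\Big(2Q+\frac\kappa s\Big)G\le CS^{1/8}S^{-3/8}=CS^{-1/4}.$$
This is summable over dyadic $S$. So $|Y(s)|\le C$ for $s\ge1$, uniformly over $X_0\in Z$.

For $X_0,X_1\in Z$, evaluate the two corresponding functions $Y$ at the same time $t\to-\infty$. Their difference is
$$\int(y-y_0)\,e\,(G_{X_0}-G_{X_1})+(y_1-y_0)\int eG_{X_1}.$$
The first term is $O(|t|^{1/8-1/2})$ by (4.1). The second tends to $(y_1-y_0)\Phi$. Hence $|y_1-y_0|\le C/\Phi$.

**Step 4: the excess is zero.** Now $e\le C\exp(-c|y|)$, with constants depending on the solution. Take $X_0=0$. Then $I$ is bounded, and Cauchy–Schwarz gives $\int|y|^2\kappa G\le C\sqrt b$. By (4.3),
$$I'\ge4b-C\sqrt b/s\ge3b-C/s^2 .$$
Therefore $\int_1^\infty b\,ds<\infty$, and (4.6) yields
$$Sa(S)\le\int_S^\infty b\,ds\longrightarrow0 .$$
On the other hand, (4.2) gives $(sa)'=a-b+2sq\ge0$. As $a\ge0$, we conclude that $a\equiv0$. Then $b\equiv0$ and $q\equiv0$.

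Consequently $U_0=U_3=\dots=U_n=0$. By (2.4), every slice solves (1.2).

Finally, choose a gauge in which $A$ vanishes on the vector field $z\cdot\partial_z$. Since $F$ and $Du$ also vanish on this field, $A$ and $u$ are invariant under dilations in $z$. They are therefore pulled back from $\{z=0\}$. ∎

**Proof of Theorem 3.** By Lemma 2.1, the solution is admissible and satisfies (2.5). The tube condition implies (3.4). Apply Proposition 4.1. ∎

**Proof of Theorem 1.** Consider any admissible ancient solution with $Z\ne\emptyset$ and $\Theta_\infty\le\Theta_*+\tau$. It satisfies (1.5), hence (1.3) and (2.5). By Propositions 3.5 and 4.1, it is a straight $N$-vortex. Since $0<2\pi N=\Theta_\infty<4\pi$, we have $N=1$.

Such solutions exist with $\Theta_\infty$ arbitrarily close to $\Theta_*$, so $\Theta_*=2\pi$. The theorem now follows from Lemma 2.1. ∎

## 5. Proof of Theorem 2

We use the following nondegeneracy result of Stuart [St] and Gustafson–Sigal [GS].

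> For the planar $1$-vortex, the gauge-fixed second variation
> $$\mathcal Q(W)=\int_{\mathbb R^2}\big(|\nabla_yW|^2+\mathcal VW\cdot W\big)\,dy$$
> is nonnegative on $H^1$ fields $W=(\phi,\beta_1,\beta_2)$. It vanishes only on the span of $U_1,U_2$.

The statement remains true with the additional components $\beta_p$. They decouple and contribute $\int(|\nabla\beta_p|^2+|u|^2\beta_p^2)$.

Suppose that Theorem 2 fails, and take counterexamples with $\delta\to0$. Rescale them to $\varepsilon=1$, so that the unit scale becomes $R\to\infty$. We omit the sequence index, and $o(1)$ refers to this sequence.

Fix $M$. By (1.5), the integrals $\int e\rho_X$ and $\int e\rho_0$ at time $-R^2/\delta$ differ by $o(1)$, uniformly for $X\in P_{MR}$. Recall that $\Theta_*=2\pi$. By monotonicity, for any fixed $M$ and $\delta'$, the solutions are eventually $\delta'$-pinched at $(X_0,R)$ for all $X_0\in Z\cap P_{MR}$.

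### Step 1: the zero set is a graph

By Lemma 3.2, we may rotate so that the map $x\mapsto y$ is $o(R)$-flat at $(0,R)$. It is then $o(R)$-flat at $(X_0,R)$ for all $X_0\in Z\cap P_{MR}$.

Translate any sequence of such points $X_0$ to the origin. By Lemma 2.2(b) and Theorem 1, the solutions subconverge to a straight $1$-vortex. Its zero set is a plane $x_*+\Pi$ with $|x_*|\le C$.

We claim that $\Pi=\{y=0\}$. Fix a small $\eta$, let $\delta'$ be the constant of Corollary 3.4, and apply that corollary with $f_R=y$. At a scale $r\in[1/\delta',1/(\sigma\delta')]$ we obtain $f_r$ with
$$|\nabla f_r-\nabla y|\le C\eta,\qquad |f_r|\le4\eta r\quad\text{on }Z\cap P_r(X_0).$$
The scale $r$ stays bounded along the sequence, so the translated vortex sets eventually contain $((x_*+\Pi)\cap B_r)\times\{0\}$. Thus $\Pi$ is within $C\eta$ of $\{y=0\}$. Since $\eta$ is arbitrary, the claim follows.

Fix $M=M(n)\ge100$ large. In the cylinder $\{|y|,|z|\le MR,\ -M^2R^2\le t\le0\}$, all zeros of $u$ have $|y|=o(R)$. By the claim, $D_yu$ is uniformly invertible at these zeros. The zero set is therefore a finite covering of the convex base, and so a union of disjoint graphs.

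There is at least one graph, by the claim applied at $0\in Z$. If there were two, their mutual distance would tend to infinity, and each would carry energy at least $2\pi-o(1)$ on every slice. For large $M$ this would give $\Theta(0,R^2)\ge3\pi$, which is impossible.

So the zero set is a single graph $\Gamma=\{y=\zeta(z,t)\}$. We have $|\nabla\zeta|+|\partial_t\zeta|=o(1)$, and all higher derivatives of $\zeta$ are bounded. By the claim and (2.7), there is a constant $\ell\ge1$ such that in $P_{50R}$
$$Z\subset\{|y-\zeta|\le\ell\},\qquad w+\sum_{j=0}^n|U_j|\le C\exp(-c|y-\zeta|). \tag{5.1}$$

For $X\in\Gamma$, let $T_X=\ker Du(X)$ be the tangent plane of the time slice of $\Gamma$. Define
$$\mathcal K(X)=\sup_{P_\ell(X)}\max\{|U_0|,\ |U_v|:\ v\in T_X,\ |v|=1\}.$$
By the claim, $\mathcal K=o(1)$ uniformly on $\Gamma\cap P_{50R}$.

Interior estimates for (2.3) bound $\nabla U_v$ and $\partial_tU_v$ at $X$ by $C\mathcal K(X)$, for unit $v\in T_X$. These control the derivatives of $\ker Du$ along $\Gamma$. Also $|\partial_t\zeta|\le C|U_0|$. Hence
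$$|\partial_t\zeta|+|\nabla^2\zeta|+|\nabla\partial_t\zeta|\le C\mathcal K. \tag{5.2}$$

### Step 2: the equation of the zero set

Let $\lambda\to0$ along the sequence, with $\lambda\ge1/R$. Write $g\prec\lambda^l$ if $|g|\le C_\omega\lambda^{l-\omega}$ for every $\omega>0$.

We repeatedly use interpolation in the following form. If all derivatives of $g$ are bounded and $g\prec\lambda^l$, then every derivative of $g$ is $\prec\lambda^l$ on a slightly smaller domain. It suffices to assume the bound for the $L^2(dy)$ norms of the slices of $g$.

**Lemma 5.1.** Let $X_0\in\Gamma\cap P_{40R}$, and suppose that $\mathcal K\le2\lambda$ on $\Gamma\cap P_{1/\lambda}(X_0)$. Then $(\mathbf v-\mathbf H)(X_0)\prec\lambda^2$. Moreover, in coordinates with $X_0=0$ and $\nabla\zeta(0)=0$,
$$\mathcal K(0)\le C\sup_{P_\ell}\big(|\nabla\zeta|+|\partial_t\zeta|\big)+o(\lambda). \tag{5.3}$$

*Proof.* The change of coordinates involves a rotation of size $o(1)$, which preserves the conclusions of Step 1. Let $L=(\log\lambda)^2$. Then $L\prec1$, while $\exp(-cL)$ is smaller than every power of $\lambda$. Write $\mathcal B_l=\{|y|,|z|\le lL,\ -lL\le t\le0\}$. In this proof $a,b\in\{1,2\}$ and $\mu\in\{0,3,\dots,n\}$.

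By (5.2), $|\nabla\zeta|\le C\lambda L$ on $\mathcal B_6$. By (5.1) and the definition of $\mathcal K$, we get $|U_\mu|\le C\lambda L$ on $Z\cap\mathcal B_5$. Lemma 2.2(c) and (2.6) then give $U_\mu\prec\lambda$ on all of $\mathcal B_4$. The derivatives of $U_\mu$ obey the same bound on $\mathcal B_3$. Since
$$\nabla_pU_a=\nabla_aU_p-(iF_{pa}u,\nabla F_{pa}),$$
we also have $\nabla_pU_a\prec\lambda$ there.

Choose a cutoff $\chi(y)$ equal to $1$ on $|y|\le L$ and supported in $|y|\le2L$. Put $V_j=\chi U_j$ for $0\le j\le n$. By (5.1) and interpolation, these fields solve (2.3) up to errors $O(\exp(-cL))$.

On each slice, decompose
$$V_\mu=c_{\mu a}(z,t)V_a+W_\mu,\qquad \int W_\mu\cdot V_a\,dy=0 .$$
The matrix $\mathcal M_{ab}=\int V_a\cdot V_b\,dy$ is uniformly invertible by Step 1. Thus $c_{\mu a}$ and its derivatives are $\prec\lambda$, and $\partial_p\mathcal M_{ab}\prec\lambda$. The remainder satisfies
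$$(\partial_t-\nabla_j\nabla_j+\mathcal V)W_\mu=-\big((\partial_t-\Delta_z)c_{\mu a}\big)V_a+E_\mu, \tag{5.4}$$
where
$$E_\mu=2\,\partial_pc_{\mu a}\,\nabla_pV_a+O(\exp(-cL))\prec\lambda^2 .$$

We next show that, for some $c_0>0$ and on every slice,
$$\mathcal Q(W)\ge c_0\int|W|^2dy \tag{5.5}$$
whenever $W$ is supported in $|y|\le2L$ and orthogonal to $V_1,V_2$. Here $\mathcal Q$ is formed with the coefficients of that slice.

If not, there are slices and such fields with $\int|W|^2=1$ and $\mathcal Q(W)\le o(1)$. Centre the slices at the zero of $u$. After gauge changes, the coefficients converge to those of the planar vortex, and $W$ converges weakly in $H^1_{\rm loc}$ to some $W_\infty$.

By (5.1), $\mathcal V-\mathrm{Id}$ and $V_a$ decay exponentially, uniformly on the support of $W$. So $\int(\mathcal V-\mathrm{Id})W\cdot W$ passes to the limit. Its limit is at most $-1$, hence $W_\infty\ne0$. Also $W_\infty$ is orthogonal to $U_1,U_2$, and $\mathcal Q(W_\infty)\le0$ by lower semicontinuity. This contradicts nondegeneracy and proves (5.5).

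Pair (5.4) with $W_\mu$ in $L^2(dy)$. The first term on the right drops out by orthogonality. By (5.5), the bounded function $g=\int|W_\mu|^2dy$ satisfies
$$(\partial_t-\Delta_z+c_0)\,g\le c_0^{-1}\int|E_\mu|^2dy\prec\lambda^4 .$$
By (2.6), $g\prec\lambda^4$ on $\mathcal B_2$. Therefore $W_\mu\prec\lambda^2$ on $\mathcal B_1$.

Differentiate $u(\zeta(z,t),z,t)=0$ and compare with the first component of $U_\mu=c_{\mu a}U_a+W_\mu$. Since $D_yu$ is uniformly invertible on $\Gamma$, we find, with $\partial_0=\partial_t$,
$$c_{\mu a}+\partial_\mu\zeta_a\prec\lambda^2. \tag{5.6}$$
Together with the bound on $W_\mu$, this proves (5.3).

Finally, multiply $\partial_k\mathcal S_{ak}=-2U_0\cdot U_a$ by $\chi^2$ and integrate in $y$. This gives
$$\partial_p(\mathcal M_{ab}c_{pb})=\mathcal M_{ab}c_{0b}+O(\exp(-cL)).$$
Hence $\partial_pc_{pa}-c_{0a}\prec\lambda^2$. By (5.6) and interpolation, $\partial_t\zeta-\Delta\zeta\prec\lambda^2$ at the origin. There $\nabla\zeta=0$, so this vector equals $\mathbf v-\mathbf H$. ∎

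### Step 3: uniform estimates

Suppose that $X_0\in\Gamma\cap P_{31R}$ and
$$\mathcal K\le2\lambda\quad\text{on }\Gamma\cap P_{10/\lambda}(X_0). \tag{5.7}$$
Use coordinates with $X_0=0$ and $\nabla\zeta(0)=0$. Let $(g^{pq})$ be the inverse of the matrix $(\delta_{pq}+\partial_p\zeta\cdot\partial_q\zeta)$, and put
$$E=\partial_t\zeta-g^{pq}\partial_{pq}\zeta .$$
The normal part of $(E,0)$ is $\mathbf v-\mathbf H$. Applying Lemma 5.1 at every point of $\Gamma\cap P_{9/\lambda}(X_0)$ gives $E\prec\lambda^2$. By interpolation, the same holds for the derivatives of $E$.

Set $\tilde\zeta(z,t)=\lambda\zeta(z/\lambda,t/\lambda^2)$ on $\{|z|\le3,\ -9\le t\le0\}$. It solves
$$\partial_t\tilde\zeta-g^{pq}\partial_{pq}\tilde\zeta=\tilde E,\qquad \|\tilde E\|_{C^{\alpha,\alpha/2}}\prec\lambda^{1-\alpha}.$$
By (5.2), $\nabla^2\tilde\zeta$ and $\partial_t\tilde\zeta$ are bounded. So the coefficients $g^{pq}$ are bounded in $C^{\alpha,\alpha/2}$.

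Since $\nabla\tilde\zeta\to0$, every uniform limit of $\tilde\zeta$ is caloric and independent of $z$. It also vanishes at the origin, so it is zero. Schauder estimates now give
$$\|\tilde\zeta\|_{C^{2+\alpha,1+\alpha/2}(\{|z|\le2,\ -4\le t\le0\})}\to0. \tag{5.8}$$
In particular $\sup_{P_\ell}(|\nabla\zeta|+|\partial_t\zeta|)=o(\lambda)$. By (5.3),
$$\mathcal K(X_0)=o(\lambda). \tag{5.9}$$

We claim that eventually $\mathcal K\le1/R$ on $\Gamma\cap P_{11R}$. Otherwise, start at a point $X$ of this set with $\mathcal K(X)>1/R$. If some $X'\in\Gamma\cap P_{10/\mathcal K(X)}(X)$ has $\mathcal K(X')>2\mathcal K(X)$, move to $X'$ and repeat.

The total displacement is at most $20R$, and the process stops because $\mathcal K$ is bounded. The final point $X_0$ satisfies (5.7) with $\lambda=\mathcal K(X_0)$. Here $\lambda\ge1/R$, and $\lambda\to0$ by Step 1. This contradicts (5.9), and the claim follows.

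We may therefore take $\lambda=1/R$ in (5.7), with $X_0$ the point of $\Gamma$ over $(z,t)=(0,0)$. This point is at bounded distance from the origin. Return to the original scale, where $\varepsilon=1/R$. Then (5.8) gives the required bound on $\zeta$. Lemma 5.1 gives $\mathbf v-\mathbf H\prec\varepsilon$, so eventually $|\mathbf v-\mathbf H|\le\varepsilon^\alpha$.

The members of our sequence thus eventually satisfy the conclusion of Theorem 2. This contradiction completes the proof. ∎
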